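\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\sc Proof:}}{\hfill $\Box$ \vspace{2 ex}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center} {\large Semisimple orbits and reflections in the Galois groups of random polynomials} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent 2020 AMS Primary Subject Classifications: 11R32, 11C08, 11T06, 20F55

\medskip
\noindent Proposed running head: Reflections in random Galois groups

\begin{abstract}
Reduction modulo $p$ turns an integer polynomial into a semisimple orbit, whose stabilizer in the Weyl group controls inertia at $p$. This is used to study polynomials of degree $n$ with fixed non-zero end coefficients, the other coefficients being independent with any fixed non-constant law on the integers. It is proved that, outside an event of probability $O(n^{-1/15})$, some prime divides the discriminant exactly once. Hence the Galois group contains a transposition and the discriminant is not a square. This removes the alternating group from the known theorems on random polynomials of bounded height. For example, if the coefficients are uniform on at least $35$ consecutive integers, the Galois group is $S_n$ with probability tending to one. The analog in type $B$ gives the full hyperoctahedral group for reciprocal polynomials.
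\end{abstract}

\section{Introduction}

This paper concerns the Galois group of a random integer polynomial whose degree $n$ grows while the law of its coefficients stays fixed. Odlyzko and Poonen \cite{OP} conjectured that a polynomial with coefficients $0,1$ and constant term $1$ is almost always irreducible, and one expects its group to be $S_n$. Bary-Soroker and Kozma \cite{BK} showed that the group almost always contains $A_n$ when the coefficients are uniform on an interval whose length has four distinct prime factors. With Koukoulopoulos \cite{BKK} they extended this to all intervals of at least $35$ integers. Breuillard and Varj\'u \cite{BV} treated general laws, assuming the Riemann hypothesis for Dedekind zeta functions.

These results do not decide between $A_n$ and $S_n$, because they do not show that the discriminant is rarely a square. Bary-Soroker and Goldgraber \cite{BG} obtain $S_n$ when the range of the coefficients tends to infinity, and they record the bounded case as open. The same obstacle appears in the work of Hokken and Koukoulopoulos \cite{HK} on reciprocal polynomials. We know of no earlier proof that the probability of a square discriminant tends to zero for any fixed bounded law. Here it is proved, unconditionally and for every non-constant law, that
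\[ \Prob\big(\mbox{no prime divides the discriminant exactly once}\big) = O(n^{-1/15}). \]

A related viewpoint is that of Fulman \cite{F}, who built on \cite{DMP}. He regards a polynomial over $\F_p$ as a semisimple orbit of a Lie algebra and reads off from it a conjugacy class of the Weyl group. He compares the law of this class, for a uniformly chosen orbit, with a shuffling measure assembled from the parabolic subgroups, and he points to Frobenius elements of Galois groups as a possible application. We too compare our polynomial with a uniformly chosen orbit and read off an element of the Weyl group. However, the sign of Frobenius depends on the large irreducible factors modulo $p$, which we cannot control. We therefore use the parabolic subgroup itself. About one orbit in $p$ has a stabilizer generated by one reflection, and that reflection usually lifts to inertia. The divergence of $\sum 1/p$ then suggests that some prime will supply a reflection.

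Section \ref{definition} defines the model and makes this lifting precise. The difficulty is to show that a double root modulo $p$ is usually the {\it only} repeated root. To save a power of $n$ one needs primes as large as $\exp(n^{1/15})$, although the coefficients may take just two values. Section \ref{large} excludes repeated factors of large degree by interpolating a differential equation, and is the main new step. Section \ref{small} handles factors of small degree by a method of Konyagin \cite{Ko}. Section \ref{galois} applies a sieve and determines the Galois groups, and Section \ref{refine} discusses what remains open.

\section{Definition and Properties of the Random Orbit} \label{definition}

First we recall the picture in \cite{F}. The monic polynomials of degree $n$ over $\F_p$ are the rational semisimple orbits of $gl_n$. An orbit is a list of roots, taken up to the action of $W=S_n$. The stabilizer of the list is a parabolic subgroup, with one factor $S_e$ for each root of multiplicity $e$. Fulman's face weights, summed over a conjugacy class of parabolic subgroups, give the proportion of orbits which are split and have a stabilizer in that class. The stabilizer is generated by one reflection exactly when there is one double root and no other repeated root. Reciprocal polynomials have a similar description, with $W=W(B_n)$ the group of signed permutations acting on a maximal torus of the symplectic group.

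Both cases will be treated together. Put $P_0=1$, and for $j \geq 1$ define a monic $P_j \in \Z[x]$ of degree $j$ by
\[ P_j(x)=x^j \quad (\mbox{type } A), \qquad P_j(z+z^{-1})=z^j+z^{-j} \quad (\mbox{type } B). \]

\medskip
{\bf Definition:} Let $\eps>0$ and let $\Delta$ be a positive integer. Let $a_1,\cdots,a_{n-1}$ be independent random integers, each satisfying
\begin{equation} \label{spread}
\sum_{b \in \Z} \min\{\Prob(a_j=b),\Prob(a_j=b+\Delta)\} \geq \eps .
\end{equation}
Let $a_0,a_n$ be fixed integers. Put $N=a_0a_n\Delta$ in type $A$ and $N=a_n\Delta$ in type $B$, and assume that $0<|N| \leq e^n$. Define
\[ f=\sum_{j=0}^n a_jP_j . \]
In type $A$ let $F=f$. In type $B$ let $F$ be the reciprocal polynomial
\[ F(z)=z^nf(z+z^{-1})=a_0z^n+\sum_{j=1}^n a_j(z^{n+j}+z^{n-j}). \]

Here are some comments and conventions.

\begin{itemize}
\item Every non-constant law on $\Z$ satisfies (\ref{spread}) for some $\eps$ and $\Delta$. For the uniform law on two or more consecutive integers take $\eps=1/2$ and $\Delta=1$. For random signs take $\eps=1/2$ and $\Delta=2$. Random end coefficients can be handled by conditioning on them.

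\item Let $w(b)$ be half of the $b$th term of (\ref{spread}). The measure which, for every $b$, places mass $w(b)$ at both $b$ and $b+\Delta$ is dominated by the law of $a_j$. Its total mass is at least $\eps$. Thus we may write
\begin{equation} \label{split}
a_j=b_j+\Delta\eta_j\xi_j ,
\end{equation}
where $b_j \in \Z$ is random, $\eta_j \in \{0,1\}$ has mean $\eps$, and $\xi_j$ is a fair bit independent of $(b_j,\eta_j)$. The triples for different $j$ are independent.

\item Write ${\bf e}(\theta)=e^{2\pi i\theta}$, and let $\|\theta\|$ be the distance from $\theta$ to $\Z$. Since $|\cos \pi\theta| \leq 1-4\|\theta\|^2$, equation (\ref{split}) gives
\begin{equation} \label{char}
|\E\,{\bf e}(\theta a_j)| \leq 1-\eps+\eps|\cos \pi\Delta\theta| \leq \exp(-4\eps\|\Delta\theta\|^2).
\end{equation}

\item Constants depend only on $\eps$ unless stated otherwise, and $n$ is assumed large in terms of $\eps$. Put
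\[ t=\lfloor n^{1/7} \rfloor, \qquad y=\exp(n^{1/15}\log n). \]
A prime $p$ is {\it usable} if $n<p \leq y$ and $p \nmid N$. At most $n/\log n$ primes above $n$ divide $N$, so Mertens' theorem gives
\begin{equation} \label{mertens}
\sum_{p \ \mathrm{usable}} \frac1p=\frac{\log n}{15}+O(1).
\end{equation}
\end{itemize}

For a usable prime $p$ and an integer $0 \leq a<p$, let $E_{p,a}$ be the event
\[ p \mid f(a), \qquad p^2 \nmid f(a), \qquad p \mid f'(a), \qquad p \nmid f''(a). \]
It depends only on $f$ modulo $(p^2,(x-a)^3)$. A uniformly chosen residue class satisfies it with probability
\[ \omega_p=\frac{1}{p^2}\Big(1-\frac1p\Big)^2 . \]
Summing over $a$ gives about $1/p$, as in the introduction. The following lemma is classical.

\begin{lemma} \label{inertia}
Suppose that $E_{p,a}$ holds and that $a$ is the only repeated root of $f$ in $\overline{\F}_p$. In type $B$ suppose also that $p \nmid f(2)f(-2)$. Then $p$ divides $\disc(f)$ exactly once, $F$ is separable, and the Galois group of $F$ over $\Q$ contains a reflection. In type $A$ this is a transposition. In type $B$ it has the form $(z_1 \ z_2)(z_1^{-1} \ z_2^{-1})$, where $z_2 \neq z_1^{\pm 1}$.
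\end{lemma}

\begin{proof}
By Hensel's lemma $f=a_ngh$ with $g,h \in \Z_p[x]$ monic, where $g$ reduces to $(x-a)^2$ and the reduction of $h$ is separable and does not vanish at $a$. Write $g(x+a)=x^2+bx+c$. Then $p \mid b$, and $c$ has valuation one because $f(a)=a_nch(a)$. As $p$ is odd, $\disc(g)=b^2-4c$ has valuation one. The other factors in
\[ \disc(f)=a_n^{2n-2}\,\disc(g)\,\disc(h)\,\mathrm{Res}(g,h)^2 \]
are units. The roots of $h$ are unramified and $g(x+a)$ is Eisenstein. Hence some element $\sigma$ of inertia exchanges the roots $\alpha_1,\alpha_2$ of $g$ and fixes the roots of $h$.

In type $B$, the roots of $F$ are those of the polynomials $z^2-\alpha z+1$, where $f(\alpha)=0$. Each $\alpha^2-4$ is a unit, so the two roots over $\alpha$ have distinct reductions. Since $\sigma$ preserves reductions, it fixes the roots of $F$ over roots of $h$. It exchanges each root over $\alpha_1$ with the root over $\alpha_2$ that has the same reduction.
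\end{proof}

\section{Repeated Factors of Large Degree} \label{large}

This section shows that $f$ modulo $p$ rarely has a repeated irreducible factor of large degree. A union bound over such factors fails, as there are too many of them. For $p$ small compared with $n$ one could follow Poonen \cite{P} and vary the coefficients $a_{pj}$, which do not affect $f'$ modulo $p$. For $p>n$ there are no such coefficients to vary.

Instead we write $f=u+\delta$ and view a repeated root as a tangency between the graphs of $u$ and $-\delta$. All the possible $-\delta$ satisfy one differential equation of fairly low degree, and this limits the number of tangencies unless $u$ satisfies it too. Interpolation was used to count tangencies in \cite{ESZ}. Lemma \ref{ode} bounds the number of solutions of the equation. It adapts an argument from the list decoding of multiplicity codes \cite{Kop}.

\begin{lemma} \label{ode}
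Let $p>n$ be prime and let $k \geq 1$. Let $Q \in \F_p[x,Y,Z]$ be non-zero, of degree at most $kn$ in $x$ and of total degree $e \leq k$ in $Y,Z$. Then at most $e(2knp)^3$ polynomials $u \in \F_p[x]$ of degree at most $n$ satisfy $Q(x,u,u')=0$.
\end{lemma}

\begin{proof}
Fix $k$ and use induction on $e$. For $e=0$ there are no solutions. Let $e \geq 1$, and denote partial derivatives by subscripts.

Suppose that $Q_Y=Q_Z=0$. Then $Q=\sum_{i=0}^{p-1}x^iG_i^p$ with $G_i \in \F_p[x,Y,Z]$. Since $1,x,\cdots,x^{p-1}$ is a basis of $\F_p[x]$ over $\F_p[x^p]$, a solution of $Q$ is a solution of every $G_i$. Some $G_i$ is non-zero and has smaller degree in $Y,Z$, so induction applies.

Otherwise, put $S=Q$ if $Q_Z \neq 0$, and put $S=Q_x+ZQ_Y$ if $Q_Z=0$. Every solution of $Q$ is a solution of $S$; in the second case this follows by differentiating $Q(x,u,u')=0$. The polynomial $S_Z$ equals $Q_Z$ in the first case and $Q_Y$ in the second. So it is non-zero and has degree less than $e$ in $Y,Z$. By induction at most $(e-1)(2knp)^3$ solutions have $S_Z(x,u,u')=0$.

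For any other solution, $S_Z(x,u,u')$ is a non-zero polynomial of degree at most $2kn$. Choose an extension $K$ of $\F_p$ with $2kn<|K| \leq 2knp$, and a point $a \in K$ at which this polynomial does not vanish. We claim that the triple $(a,u(a),u'(a)) \in K^3$ determines $u$.

Suppose that $u+v$ is a second solution giving the same triple. Then $v$ vanishes at $a$ to some order $r$ with $2 \leq r \leq n<p$, so $v'$ vanishes to order exactly $r-1$. Expanding $S(x,u+v,u'+v')=0$ gives
\[ S_Z(x,u,u')\,v' \equiv 0 \pmod{(v,\,v'^2)}. \]
The left side has order $r-1$ at $a$, while $v$ and $v'^2$ have order at least $r$. This contradiction proves the claim. So there are at most $|K|^3 \leq (2knp)^3$ further solutions.
\end{proof}

\begin{theorem} \label{big}
Let $p>n$ be a prime not dividing $\Delta$, and let $1 \leq m \leq n$. The probability that $f$ modulo $p$ is divisible by the square of an irreducible polynomial of degree at least $m$ is at most
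\[ 6n\,e^{-\eps(m-1)/4}+648 \cdot 4^m(np)^3e^{-\eps(n-m)/2}. \]
\end{theorem}

\begin{proof}
Condition on all $b_j$ and $\eta_j$ in (\ref{split}), and work in $\F_p[x]$. Put
\[ \delta=\Delta\sum_{1 \leq j<m}\eta_j\xi_jP_j, \qquad u=f-\delta, \]
\[ q=2^{\eta_1+\cdots+\eta_{m-1}}, \qquad M=2^{\eta_m+\cdots+\eta_{n-1}}. \]
The $P_j$ are monic of distinct degrees. Hence $\delta$ is uniform on a set $\mathcal{D}$ of $q$ polynomials of degree less than $m$, and $u$ is independent of $\delta$ and uniform on a set of $M$ polynomials of degree at most $n$.

Let $k=\lceil 2\sqrt{q} \rceil \leq 3\sqrt{q}$. Consider polynomials $Q(x,Y,Z)$ of degree at most $km$ in $x$ and total degree at most $k$ in $Y,Z$. They form a space of dimension $(km+1)\binom{k+2}{2}>2q(km+1)$. The requirement
\begin{equation} \label{interp}
Q(x,-\delta,-\delta')=0 \qquad \mbox{for all } \delta \in \mathcal{D}
\end{equation}
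imposes at most $q(2km+1)$ linear conditions. Fix a non-zero $Q$ satisfying it. By Lemma \ref{ode}, the chance that $Q(x,u,u')=0$ is at most
\[ \frac{k(2knp)^3}{M} \leq \frac{648 \cdot 4^m(np)^3}{M}. \]

Now fix $u$ with $Q(x,u,u') \neq 0$. Call $\delta \in \mathcal{D}$ bad if $u+\delta$ has a repeated root of degree at least $m$ over $\F_p$, and choose one such root $\alpha_\delta$. At $\alpha_\delta$ the pairs $(u,u')$ and $(-\delta,-\delta')$ take the same value. So by (\ref{interp}), $\alpha_\delta$ is a root of $Q(x,u,u')$.

Distinct bad elements $\delta_1,\delta_2$ give distinct roots. Indeed a common root would be a root of $\delta_1-\delta_2$, which is non-zero and has degree less than $m$. Since $Q(x,u,u')$ has degree at most $2kn$, the proportion of bad $\delta$ is at most $2kn/q \leq 6n/\sqrt{q}$.

It remains to average over the $\eta_j$, using
\[ \E\,q^{-1/2}=(1-\eps+\eps/\sqrt2)^{m-1} \leq e^{-\eps(m-1)/4}, \qquad \E\,M^{-1}=(1-\eps/2)^{n-m} \leq e^{-\eps(n-m)/2}. \]
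\end{proof}

\section{Repeated Factors of Small Degree} \label{small}

This section shows that $f$ behaves like a uniformly chosen orbit at any short list of points of small degree, provided that roots of unity of small order are avoided. The method is that of Konyagin \cite{Ko}, as developed in \cite{BV} and \cite{HPX}. We need a version modulo $p^2$ and for both types, so a proof is included.

The one outside input is Dobrowolski's lower bound for the Mahler measure \cite{D}, in the following weak form. There is an absolute constant $c_0>0$ such that a non-zero algebraic integer of degree at most $t$, all of whose conjugates have modulus less than $\exp(c_0/t^2)$, is a root of unity.

A {\it site} is a pair $(p,h)$, where $p$ is usable and $h \in \F_p[x]$ is monic and irreducible. In type $A$ we require $h \neq x$. Fix a monic lift $\tilde h \in \Z[x]$, taking $x-a$ with $0 \leq a<p$ when $h$ is linear, and put
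\[ R(p,h)=\Z[x]/(p^2,\tilde h^3). \]
This is a local ring of order $p^{6\deg h}$. By the Chinese remainder theorem, $\Z[x]$ maps onto the product $R$ of the rings attached to any finite set of sites.

Let $\Phi_r$ be the $r$th cyclotomic polynomial, of degree $\varphi(r)$. Call $(p,h)$ {\it exceptional} if $h$ has a root equal to $\zeta$ (type $A$) or $\zeta+\zeta^{-1}$ (type $B$), where $\zeta \in \overline{\F}_p$ is a root of some $\Phi_r$ with $\varphi(r) \leq t$. Otherwise call it {\it generic}. Since $\varphi(r) \geq \sqrt{r/2}$, there are at most $2t^3$ exceptional sites over each prime. In type $B$ they include $(p,x-2)$ and $(p,x+2)$.

For a product $R$ as above, define a ring $R^\sharp$, a unit $z \in R^\sharp$ and an $R$-linear map $\tau:R^\sharp \rightarrow R$ as follows.
\begin{itemize}
\item In type $A$, let $R^\sharp=R$, let $z=x$, and let $\tau$ be the identity.
\item In type $B$, let $R^\sharp=R[z]/(z^2-xz+1)$ and let $\tau$ be the trace.
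\end{itemize}
In both cases $|R^\sharp| \leq |R|^2$, the powers $z^j$ with $j \in \Z$ span $R^\sharp$ additively, and $\tau(z^j)=P_j$ for $j \geq 1$. The map $\tau$ is onto because $2$ is a unit. The construction commutes with products. If all sites of $R$ are generic and $\varphi(r) \leq t$, then $\Phi_r(z)$ lies in no maximal ideal of $R^\sharp$ and so is a unit.

In the next two statements $R=R_1 \times R_2$ is the product of the rings of a finite set of sites, every site of $R_1$ is generic, and $|R|^2<2^t$. The factor $R_2$ may be trivial.

\begin{lemma} \label{window}
Let $\chi$ be an additive character of $R^\sharp$ which is non-trivial on $R_1^\sharp$, and write $\chi(z^j)={\bf e}(\theta_j)$. Put $\ell=\lceil t^2/c_0 \rceil$ and $L=(\ell+2)t$. Then among any $L$ consecutive integers there is a $j$ with $\|\theta_j\| \geq 1/(t+1)$.
\end{lemma}

\begin{proof}
For any unit $w \in R^\sharp$, two of the $2^{t+1}$ polynomials of degree at most $t$ with coefficients $0,1$ agree at $w$. Take their difference, remove a power of the variable, and adjust the sign. This gives a monic polynomial vanishing at $w$, of degree at most $t$, with coefficients in $\{0,\pm1\}$ and non-zero constant term. Let $g$ and $g_1$ be such polynomials for $w=z$ and $w=z^\ell$, and put $G(X)=g_1(X^\ell)$.

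Let $H \in \Z[X]$ be the monic greatest common divisor of $g$ and $G$. Its roots are non-zero algebraic integers of degree at most $t$. The roots of $g_1$ have modulus less than $2$, so those of $H$ have modulus less than $2^{1/\ell}<\exp(c_0/t^2)$. Therefore $H$ is a product, possibly empty, of polynomials $\Phi_r$ with $\varphi(r) \leq t$. In particular $H(z)R^\sharp$ contains $R_1^\sharp$.

Suppose that for $j_0 \leq j<j_0+L$ we can choose real representatives with $|\theta_j|<1/(t+1)$. For a polynomial $A=\sum A_iX^i$ write $(A\theta)_j=\sum A_i\theta_{j+i}$, whenever all the indices lie in this range. Since $g(z)=G(z)=0$, the numbers $(g\theta)_j$ and $(G\theta)_j$ are integers. Each is a signed sum of at most $t+1$ of the $\theta_i$, and so is zero.

Write $H=Ag+BG$ with $A,B \in \Q[X]$ and both products of degree at most $(\ell+1)t$. It follows that $(H\theta)_j=0$ for $j_0 \leq j<j_0+t$. Thus $\chi(z^jH(z))=1$ for $t$ consecutive values of $j$. Any $t$ consecutive powers of $z$ span $R^\sharp$, because $g(z)=0$ and the end coefficients of $g$ are $\pm1$. So $\chi$ is trivial on $H(z)R^\sharp$, hence on $R_1^\sharp$. This is a contradiction.
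\end{proof}

\begin{theorem} \label{equi}
There is a constant $c>0$ such that, with $\rho=\exp(-cn^{2/7})$, all subsets $U_1 \subseteq R_1$ and $U_2 \subseteq R_2$ satisfy
\[ \left| \Prob(f \in U_1 \times U_2)-\frac{|U_1|}{|R_1|}\,\Prob(f \in U_2) \right| \leq \rho . \]
\end{theorem}

\begin{proof}
Expand the indicator function of $U_1 \times U_2$ in additive characters $\psi$ of $R$. All coefficients have modulus at most one. The characters trivial on $R_1$ contribute $\frac{|U_1|}{|R_1|}\Prob(f \in U_2)$.

If $\psi$ is non-trivial on $R_1$, put $\chi(w)=\psi(\Delta\tau(w))$. This character is non-trivial on $R_1^\sharp$, since $\Delta$ is a unit and $\tau$ is onto. For $j \geq 1$ we have $\psi(\Delta P_j)=\chi(z^j)={\bf e}(\theta_j)$. So (\ref{char}) and Lemma \ref{window} give
\[ |\E\,\psi(f)| \leq \exp\Big(-4\eps\sum_{j=1}^{n-1}\|\theta_j\|^2\Big) \leq \exp\Big(-\frac{4\eps}{(t+1)^2}\Big\lfloor\frac{n-1}{L}\Big\rfloor\Big). \]
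Now $L=O(t^3)$ and $n/t^5 \geq n^{2/7}$, while there are fewer than $2^t$ characters. The theorem follows.
\end{proof}

At exceptional sites a standard Littlewood--Offord estimate will be enough.

\begin{lemma} \label{lo}
For every site $(p,h)$, the probability that $h$ divides $f$ modulo $p$ is $O(n^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a root of $h$. In type $A$ no $P_j(\alpha)$ vanishes. In type $B$ no two consecutive ones vanish, since $\zeta^{2j}=\zeta^{2j+2}=-1$ is impossible for $p$ odd. A uniformly chosen $\F_p$-linear functional on $\F_p(\alpha)$ kills a given non-zero element with probability $1/p$. Hence there is a functional $\lambda$ such that $v_j=\Delta\lambda(P_j(\alpha))$ is non-zero for all $j$ in a set $J \subseteq \{1,\cdots,n-1\}$ of size at least $(n-2)/4$.

By Fourier inversion, (\ref{char}), and the inequality of arithmetic and geometric means,
\begin{align*}
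\Prob\big(\lambda(f(\alpha))=0\big) & \leq \frac1p\sum_{k \in \F_p}\prod_{j \in J}\exp\big(-4\eps\|kv_j/p\|^2\big) \\
& \leq \frac1p\sum_{k \in \F_p}\exp\big(-4\eps|J|\,\|k/p\|^2\big) \leq \frac1p+\int_{-\infty}^{\infty}e^{-4\eps|J|s^2}\,ds .
\end{align*}
As $p>n$, this is $O(n^{-1/2})$.
\end{proof}

\section{Galois Groups of Random Polynomials} \label{galois}

The question left by \cite{BK}, \cite{BKK} and \cite{BV}, and recorded as open in \cite{BG}, is the following.

\medskip
{\bf Problem 1:} Choose the coefficients of a monic polynomial of degree $n$ independently from a fixed non-constant law on $\Z$, with the constant term conditioned to be non-zero. Does the probability that the discriminant is a square tend to zero?

\medskip
Theorem \ref{main} answers this affirmatively. To apply it, condition on $a_0$ and note that $|a_0\Delta| \leq e^n$ with probability tending to one. Theorems \ref{typeA} and \ref{typeB} then determine the Galois groups.

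\begin{theorem} \label{main}
Let $f$ and $F$ be as in Section \ref{definition}, of type $A$ or $B$. With probability at least $1-Cn^{-1/15}$, where $C$ depends only on $\eps$, there is a prime for which the conclusions of Lemma \ref{inertia} hold. In particular, with this probability $\disc(f)$ is not a square and the Galois group of $F$ contains a reflection.
\end{theorem}

\begin{proof}
Let $I$ be the set of generic sites of the form $(p,x-a)$. For such a site $i$, write $E_i=E_{p,a}$ and $\omega_i=\omega_p$. Each usable prime carries between $p-1-2t^3$ and $p$ sites of $I$. So $|I| \leq y^2$, and (\ref{mertens}) gives
\[ \Omega=\sum_{i \in I}\omega_i=\frac{\log n}{15}+O(1). \]

The first step is to show that some $E_i$ is likely to occur. For this we use Selberg's sieve in its orthogonal form. Let $k=\lceil \log n \rceil$, so that $k \geq 2\Omega$, and let $\mathcal{S}$ be the family of subsets of $I$ of size at most $k$. Put
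\[ X_i=\frac{\omega_i-1_{E_i}}{1-\omega_i}, \qquad \Lambda=\sum_{S \in \mathcal{S}}\prod_{i \in S}X_i, \qquad J=\sum_{S \in \mathcal{S}}\prod_{i \in S}\frac{\omega_i}{1-\omega_i}. \]
Then $|X_i| \leq 1$, and $\Lambda=J$ if no $E_i$ occurs.

Suppose for a moment that the $E_i$ were independent with probabilities $\omega_i$. Then $X_i$ would have mean zero and variance $\omega_i/(1-\omega_i)$, so $\E\Lambda^2$ would equal $J$. Also $J\prod_{i \in I}(1-\omega_i)$ would be the probability that at most $k$ of the events occur, which is at least $1/2$ by Markov's inequality. This proves the numerical bound $J \geq e^{\Omega}/2$.

For the actual events, expand $\Lambda^2$. Each term is a function, bounded by one, of the image of $f$ in a product $R$ of the rings of at most $2k$ generic sites. Here $|R|^2 \leq y^{24k}<2^t$. Under the uniform measure on $R$ the events in question are independent with probabilities $\omega_i$. By Theorem \ref{equi} with $R_2$ trivial, the expectation of the term is within $2\rho$ of its value in the independent model. Since $|\mathcal{S}| \leq (y^2+1)^k=\exp(O(n^{1/15}\log^2 n))$, we have $2\rho|\mathcal{S}|^2 \leq 1$. Therefore
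\begin{equation} \label{sieve}
\Prob(\mbox{no } E_i \mbox{ occurs}) \leq \frac{\E\Lambda^2}{J^2} \leq \frac{J+1}{J^2}=O(n^{-1/15}).
\end{equation}

The second step is to exclude other repeated roots. Put $m=\lceil 12\eps^{-1}\log y \rceil$. Say that $i=(p,x-a) \in I$ is {\it spoiled} if $E_i$ occurs and one of the following holds modulo $p$.
\begin{enumerate}
\item The square of an irreducible polynomial of degree at least $m$ divides $f$.
\item For some generic site $(p,h) \neq i$ with $\deg h<m$, the square $h^2$ divides $f$.
\item For some exceptional site $(p,h)$ with $\deg h<m$, the polynomial $h$ divides $f$.
\end{enumerate}
Suppose that $E_i$ occurs and $i$ is not spoiled. Then the hypotheses of Lemma \ref{inertia} hold. Indeed, in type $A$ the point $0$ is not a root because $p \nmid a_0$, and in type $B$ the points $\pm2$ are not roots because they are exceptional.

By Theorem \ref{big}, case 1 has probability $O(ny^{-3})$ for each usable prime. The total over all usable primes is $O(1/n)$.

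In cases 2 and 3, take $R=R(p,x-a) \times R(p,h)$. Then
\[ \log |R|^2 \leq 12m\log y=O(n^{2/15}\log^2 n), \]
so $|R|^2<2^t$ and Theorem \ref{equi} applies. For generic $h$, use it with $R_1=R$ to get
\[ \Prob(E_i \mbox{ and } h^2 \mid f) \leq \omega_i\,p^{-2\deg h}+\rho . \]
For exceptional $h$, use it with $R_1=R(p,x-a)$ and apply Lemma \ref{lo} to get
\[ \Prob(E_i \mbox{ and } h \mid f) \leq O(\omega_i\,n^{-1/2})+\rho . \]
There are at most $p^d$ polynomials $h$ of degree $d$, at most $2t^3$ exceptional ones, and at most $y^{m+2}$ pairs $(i,h)$ in all. So cases 2 and 3 have total probability at most
\[ \Omega \cdot O\big(n^{-1}+t^3n^{-1/2}\big)+y^{m+2}\rho=O(n^{-1/14}\log n). \]
Together with (\ref{sieve}), this shows that with probability $1-O(n^{-1/15})$ some $E_i$ occurs and no site is spoiled. Lemma \ref{inertia} completes the proof.
\end{proof}

The last two theorems combine Theorem \ref{main} with results of other authors, which are stated in the proofs. Constants may now depend on the law $\mu$.

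\begin{theorem} \label{typeA}
Let $\mu$ be uniform on a fixed set of $M \geq 2$ consecutive integers. Let $f$ be monic of degree $n$, its other coefficients being independent with law $\mu$ and conditioned on $f(0) \neq 0$.
\begin{enumerate}
\item If $M \geq 35$, then $f$ has Galois group $S_n$ with probability $1-O(n^{-c})$ for some $c>0$.
\item For every $M \geq 2$, the probability that $f$ has Galois group $S_n$ is bounded away from zero for large $n$.
\item Assume the Riemann hypothesis for Dedekind zeta functions. If $\mu$ is uniform on $\{0,1\}$, then $f$ has Galois group $S_n$ with probability tending to one.
\end{enumerate}
\end{theorem}

\begin{proof}
The three statements with ``$A_n$ or $S_n$'' in place of ``$S_n$'' are known. The first two are proved in \cite{BKK} and the third in \cite{BV}. Apply Theorem \ref{main} in type $A$ for each possible value of $f(0)$. It shows that the group is $A_n$ with probability $O(n^{-1/15})$.
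\end{proof}

\begin{theorem} \label{typeB}
Let $\mu$ be uniform on a fixed set of at least $35$ consecutive integers, and let $a_0,\cdots,a_{n-1}$ be independent with law $\mu$. Then
\[ z^{2n}+1+a_0z^n+\sum_{j=1}^{n-1}a_j(z^{n+j}+z^{n-j}) \]
has Galois group $W(B_n)$ with probability $1-O(n^{-c})$ for some $c>0$.
\end{theorem}

\begin{proof}
It is proved in \cite{HK} that with probability $1-O(n^{-c})$ the group is either $W(B_n)$ or one of its two subgroups of index two other than $W(D_n)=W(B_n) \cap A_{2n}$. These two subgroups are the kernels of the sign of the underlying permutation of the $n$ pairs of roots, and of the product of this sign with the sign on the $2n$ roots. Both characters take the value $-1$ on $(z_1 \ z_2)(z_1^{-1} \ z_2^{-1})$. Now condition on $a_0$ and apply Theorem \ref{main} in type $B$.
\end{proof}

\section{Refining the Estimate} \label{refine}

The exponent $1/15$ has not been optimized, and sharper forms of Lemma \ref{window}, such as the one in \cite{BV}, should improve it. Under the present method the saving is governed by $\sum 1/p$ over the usable primes. In particular, primes up to a power of $n$ could give only a logarithmic saving. This is why Theorem \ref{big} is needed for $p$ far larger than $n$.

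The probability of a non-zero square discriminant is presumably much smaller than any power of $n$. A natural way to prove this would be to use the sign of Frobenius, which gives a constant chance of success at each prime instead of a chance of about $1/p$. For a uniformly chosen orbit the law of this sign can be read from the shuffling measure of \cite{DMP} and \cite{F}. For a fixed bounded law and large $p$ we are unable to estimate it.

Finally, Theorem \ref{main} does not prove irreducibility. It holds unconditionally for coefficients $0,1$ and for coefficients $\pm1$, but the third part of Theorem \ref{typeA} still inherits the hypothesis of \cite{BV}.

\section{Acknowledgements}

The comparison with a uniformly chosen semisimple orbit, organized by parabolic subgroups, resembles one in \cite{F}. The division of repeated factors by degree follows \cite{P}. Section \ref{large} borrows techniques from \cite{ESZ} and \cite{Kop}, and Section \ref{small} adapts the argument of \cite{Ko} and \cite{BV}.

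\end{document}
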